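\documentclass[11pt]{article}
\usepackage{times,amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proofof}[1]{\begin{proof}[Proof of {#1}]}{\end{proof}}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\epsilon}
\newcommand{\ld}{\lambda}
\newcommand{\dmax}{d_{\max}}
\newcommand{\din}{\delta^-}
\newcommand{\dout}{\delta^+}
\DeclareMathOperator{\supp}{supp}

\title{Approximating Min-Cost Unsplittable Flows with Additive Violation:\\
A Reduction from Weighted to Unweighted Routing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the {\em min-cost single-source unsplittable flow} problem. Dinitz, Garg and
Goemans showed that any fractional flow $x$ can be made unsplittable while adding at most
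the largest demand $\dmax$ to the load of each arc. Their theorem says nothing about cost.
Goemans conjectured that the cost need not increase, and this was refuted in 2026. On
general digraphs, no algorithm was known that combines an additive $O(\dmax)$ violation with
{\em any} constant bound on the cost ratio.

We show that the conjecture holds up to a factor $1+\e$ in {\em either} of its two
guarantees, if a constant factor is conceded in the other. In deterministic polynomial
time, we find
(i) an unsplittable flow of cost at most $(1+\e)\,c(x)$ with loads at most
$x+O(\log\frac1\e)\,\dmax$; and
(ii) an unsplittable flow of cost $O(\frac1\e)\,c(x)$ with loads at most $x+(1+\e)\,\dmax$.
The bounds do not depend on the graph, the number of terminals, or the size of the loads.
The counterexample shows that the two $1+\e$ factors cannot be had together.

Both results use the cost-oblivious algorithm of Dinitz, Garg and Goemans as a black box.
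Earlier reductions from weighted to unweighted rounding either lose a multiplicative factor
in the loads or need two-sided error bounds, which that algorithm lacks. Ours needs only an
upper bound, and it keeps the violation additive.
\end{abstract}

\section{Introduction}
For many routing and network-design problems, we can round a fractional solution so that
packing constraints are nearly met, but only by ignoring costs. Linhares and
Swamy~\cite{LS16} asked when such an {\em unweighted} rounding algorithm yields one for the
{\em weighted} problem, and gave two answers. If the rounding stays on the minimal face of
its input, then one gets a constant-factor cost bound by inflating the constraints
{\em multiplicatively}. If it also has {\em two-sided} additive error, then one gets optimal
cost and additive violation. Algorithms with a {\em one-sided additive} guarantee fall between
these cases, and neither reduction preserves such a guarantee.

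A central algorithm of this kind is the one for {\em single-source unsplittable flow}. We
are given a digraph $G=(V,E)$ with arc costs $c\geq 0$, a source $s$, and a set $K$ of
terminals, where $t\in K$ is located at a node $v_t$ and has demand $d_t>0$. An
{\em unsplittable flow} picks one $s$--$v_t$ path $P_t$ for each $t$, and has load vector
$f=\sum_td_t\chi^{P_t}$. Let $\dmax:=\max_td_t$. We call $f$ an
{\em $(\alpha,\beta)$-rounding} of a fractional flow $x$ if
\[
c(f)\leq\alpha\cdot c(x)\qquad\text{and}\qquad f_e\leq x_e+\beta\cdot\dmax\quad\forall e\in E .
\]
Dinitz, Garg and Goemans~\cite{DGG99} achieve $\beta=1$ with no bound on $\alpha$. Goemans
conjectured that a $(1,1)$-rounding always exists (see~\cite{Sku02}). A counterexample was
found in 2026 (see~\cite{Afr26,GXLL26}). This leaves the basic question of what can be
guaranteed instead. To our knowledge, it was open whether an $(\alpha,\beta)$-rounding
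always exists for {\em any} pair of constants $\alpha,\beta$.

\paragraph{Our contributions.}
We answer this question affirmatively, and show that either constant can be taken
arbitrarily close to $1$.

\begin{theorem}\label{thm:cost}
Let $x$ be a fractional flow in an acyclic digraph, let $\e\in(0,1]$, and let
$R=\lceil12\ln(3/\e)\rceil$. In time polynomial in the input size and $\log\frac1\e$, we can
find an unsplittable flow $f$ with $c(f)\leq(1+\e)\,c(x)$ and
\[
(1-\e)\,x_e-(24R+360)\,\dmax\ \leq\ f_e\ \leq\ x_e+(24R+6)\,\dmax\qquad\forall e\in E .
\]
\end{theorem}

\begin{theorem}\label{thm:viol}
For every fractional flow $x$ and every $\e\in(0,\frac52]$, we can find a
$\bigl(1+\frac{10}{\e},\,1+\e\bigr)$-rounding of $x$ in polynomial time.
\end{theorem}

Acyclicity in Theorem~\ref{thm:cost} matters only for the lower bound on $f$, since we can
cancel flow on cycles. So every flow has a $\bigl(1+\e,O(\log\frac1\e)\bigr)$-rounding.
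Theorem~\ref{thm:viol} gives, for example, a $(5,3.5)$-rounding.

The algorithms are deterministic. Each also has a randomized version that never looks at
$c$, meets the load bounds with certainty, and has $\E[f_e]\leq\alpha x_e$ on every arc. In
particular, $(1+\e)x$ dominates a convex combination of unsplittable flows, each of which is
at most $x+O(\log\frac1\e)\dmax$.

The counterexample to Goemans's conjecture has finitely many routings, so it has no
$(1+\e,1+\e)$-rounding once $\e$ is small. Thus the two theorems cannot be merged. We do
{\em not} settle whether a $\bigl(1,O(1)\bigr)$-rounding always exists; see
Section~\ref{sec:towards}.

\medskip
The key idea is to change the fractional flow before the unweighted algorithm sees it. An
additive guarantee is also a multiplicative one on each arc whose flow is not tiny, and a
multiplicative guarantee on every arc bounds the cost. We show how to remove all tiny flow
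values with a small additive error, without changing the flow in expectation
(Lemma~\ref{lem:gran}). This gives Theorem~\ref{thm:viol}. For Theorem~\ref{thm:cost}, we
show how to commit a constant fraction of the flow to unsplittable paths, again with small
additive error and no bias (Lemma~\ref{lem:partial}). After $O(\log\frac1\e)$ such steps,
the remaining flow is cheap enough that we can afford to lose a constant factor on it.

\paragraph{Related work.}
Single-source unsplittable flow was introduced by Kleinberg~\cite{Kle96}. The earlier
cost guarantees that we know of for general digraphs all multiply the loads. Improving on
Kolliopoulos and Stein~\cite{KS02}, Skutella~\cite{Sku02} obtained $c(f)\leq c(x)$ and
$f\leq2x+\dmax$. Rounding demands to powers of $1+\e$ instead of $2$ gives
$f\leq(1+\e)x+O(\dmax/\e)$. The argument of~\cite{LS16}, applied to the algorithm
of~\cite{DGG99}, gives $c(f)\leq\frac{\ld}{\ld-1}c(x)$ and $f\leq\ld x+\dmax$ for any
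$\ld>1$. If all capacities are at least $L\cdot\dmax$, these bounds yield congestion
$1+O(1/\sqrt L)$ at constant cost ratio, whereas our theorems yield $1+O(1/L)$.

Additive guarantees with costs were known for special instances. These include demands that
divide one another~\cite{Sku02}, two-layer networks~\cite{ST93}, acyclic planar
digraphs~\cite{TVZ24}, and series-parallel digraphs~\cite{MSW25}. Morell and
Skutella~\cite{MS22} obtained $x/2-\dmax\leq f\leq2x+\dmax$ in acyclic digraphs, and
conjectured a two-sided additive bound. Swamy, Traub, Vargas Koch and
Zenklusen~\cite{STVZ26} extended~\cite{LS16} to show that such a bound would give a
cost-preserving rounding. Blauth and Zenklusen~\cite{BZ26} recently removed the cost loss
from the chain-constrained spanning-tree result of~\cite{LS16}. Their framework also incurs
a multiplicative violation.

We borrow several ideas. Grouping demands geometrically, and rounding an equal-demand part
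of the flow by flow integrality, goes back to~\cite{KS02,Sku02}. Moving terminals toward
the source is from~\cite{DGG99}. Making constant-factor progress for a constant additive
error is the pattern of partial coloring in discrepancy theory~\cite{Beck81}. The
constructions in Lemmas~\ref{lem:gran} and~\ref{lem:partial} are, as far as we know, new.

\section{An LP-relaxation and preliminaries}\label{sec:prelim}
For $z\in\R^E$ and $F\subseteq E$, write $z(F)=\sum_{e\in F}z_e$ and
$c(z)=\sum_ec_ez_e$. The {\em balance} of $z$ at a node $v$ is $z(\din(v))-z(\dout(v))$,
where $\din(v)$ and $\dout(v)$ are the arcs entering and leaving $v$. A {\em circulation}
has balance zero everywhere, and may have negative entries. Inequalities between vectors,
or between a vector and a scalar, are meant coordinate-wise.

Given capacities $\{\mathrm{cap}_e\}$, the usual relaxation is
\begin{equation}
\min\ c(x)\quad\text{s.t.}\quad
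x(\din(v))-x(\dout(v))=\sum_{t:v_t=v}d_t\ \ \forall v\neq s,\qquad
0\leq x\leq\mathrm{cap}. \tag{P}\label{lp}
\end{equation}
A {\em flow for $K$} is any $x\geq0$ satisfying these equations. An
$(\alpha,\beta)$-rounding of an optimal solution to \eqref{lp} costs at most $\alpha$ times
the optimum and exceeds each capacity by at most $\beta\dmax$. From now on we round an
arbitrary rational flow $x$, and capacities play no role.

\paragraph{Preliminaries.}
After cancelling cycles and deleting unused arcs, we may assume that $G$ is acyclic and
that no arc enters $s$. Terminals located at $s$ need no routing and are dropped whenever
they arise. Path decomposition writes
\begin{equation}\label{eq:dec}
x=\sum_{t\in K}d_t\,x^t,\qquad\text{where $x^t$ is an $s$--$v_t$ flow of value $1$.}
\end{equation}
For $K'\subseteq K$, the {\em share} of $K'$ is the flow $\sum_{t\in K'}d_tx^t$.

Call a random object {\em explicit} if its possible values and their probabilities can be
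listed in polynomial time. A constant number of successive explicit choices is again
explicit. We use two known results.

\begin{lemma}[flow integrality]\label{lem:tu}
Let $U>0$, and let $z$ be a real vector on the arcs of a digraph, all of whose balances are
integer multiples of $U$. There is an explicit random vector $Z$ with the same balances such
that $\E[Z]=z$ and $Z_e\in\bigl\{U\lfloor z_e/U\rfloor,\,U\lceil z_e/U\rceil\bigr\}$ for all $e$.
\end{lemma}

Indeed, the vectors with these balances and bounds form a polytope containing $z$. Its
vertices are integer multiples of $U$ by total unimodularity, and we can write $z$ as a
convex combination of them in polynomial time~\cite{Sch86}. We call $Z$ a
{\em $U$-rounding} of $z$.

\begin{theorem}[\cite{DGG99}]\label{thm:dgg}
Given a flow $y$ for $K$, one can find in polynomial time an unsplittable flow $f$ for $K$
with $f\leq y+\dmax$.
\end{theorem}

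We always run this algorithm on the subgraph $\supp(y)$, so that $f_e=0$ whenever $y_e=0$.

\section{An LP-rounding algorithm with near-optimal violation}\label{sec:viol}

\subsection{An overview}
Theorem~\ref{thm:dgg} can increase the cost by an unbounded factor, because it may send a
whole demand across an expensive arc that carries almost no flow. Call a flow
{\em $U$-granular} if each of its entries is $0$ or at least $U$. If $y$ is $U$-granular,
then Theorem~\ref{thm:dgg} gives $f\leq(1+\dmax/U)\,y$, which bounds every nonnegative cost.
So our goal is to make $x$ granular.

We cannot apply Lemma~\ref{lem:tu} to $x$ directly, since the demands are not multiples of
$U$. Rounding the demands instead would create an error for each terminal, and these errors
add up on heavily loaded arcs. We therefore round in two stages. First we round a part of
$x$ that delivers exactly $2U$ to each terminal. This produces a ``backbone'' that reaches
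all terminals and has at least $2U$ flow on each of its arcs. Then we round the rest of $x$
{\em relative to a flow that lies in the backbone}. Values that are not multiples of $U$ now
occur only on backbone arcs, where they do no harm.

\subsection{Algorithm details and analysis}
Let $\ld=\e/5\leq\frac12$. The algorithm for Theorem~\ref{thm:viol} is as follows.
\begin{enumerate}[nosep]
\item Let $K_0=\{t:d_t>\ld\dmax\}$ and $U_0=\ld\dmax/2$. For $i\geq1$, let
$D_i=2^{1-i}\ld\dmax$, $K_i=\{t:D_i/2<d_t\leq D_i\}$, and $U_i=D_i/4$.
\item For each nonempty $K_i$, use Lemma~\ref{lem:gran} to replace its share of $x$ by a
random $U_i$-granular flow.
\item Apply Theorem~\ref{thm:dgg} to each of these flows, and return the sum of the results.
\end{enumerate}

\paragraph{Analysis.}
We first construct the granular flow, and then analyze steps 2 and 3 for a single class.

\begin{lemma}\label{lem:gran}
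Suppose that $d_t\geq2U>0$ for all $t\in K$, and let $x$ be a flow for $K$. There is an
explicit random flow $y$ for $K$ with $\E[y]=x$ that is always $U$-granular and always
satisfies $\|y-x\|_\infty\leq3U$.
\end{lemma}

\begin{proof}
Using \eqref{eq:dec}, write $x=p+w$, where
\[
p=2U\sum_tx^t,\qquad w=\sum_t(d_t-2U)\,x^t\geq0 .
\]
The balances of $p$ are multiples of $2U$. Let $F\geq0$ be a $2U$-rounding of $p$. It
delivers $2U$ to every terminal, so $\supp(F)$ contains an $s$--$v_t$ path $P_t$ for each
$t$. The vector $q=\sum_t(d_t-2U)\chi^{P_t}$ has the same balances as $w$. Let $Z$ be a
$U$-rounding of the circulation $w-q$, and set
\[
y=F+q+Z .
\]
Then $y$ has the balances of $x$. Since $\E[q+Z\mid F]=w$, we have $\E[y]=p+w=x$. Also,
$\|F-p\|_\infty\leq2U$ and $\|q+Z-w\|_\infty\leq U$, so $\|y-x\|_\infty\leq3U$.

It remains to check nonnegativity and granularity. If $F_e>0$, then $F_e\geq2U$, so
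$y_e\geq2U+w_e-U\geq U$. If $F_e=0$, then $q_e=0$. In this case $y_e=Z_e$ is obtained by
rounding $w_e\geq0$, so it is a nonnegative multiple of $U$.
\end{proof}

\begin{lemma}\label{lem:class}
Suppose that all demands lie in $[\mu D,D]$, where $0<\mu\leq1$, and let $x$ be a flow for
$K$. There is an explicit random unsplittable flow $g$ that always satisfies
$g\leq x+\bigl(1+\frac{3\mu}2\bigr)D$, and has $\E[g]\leq\bigl(1+\frac2\mu\bigr)x$.
\end{lemma}

\begin{proof}
Obtain $y$ from Lemma~\ref{lem:gran} with $U=\mu D/2$, and obtain $g$ from $y$ by
Theorem~\ref{thm:dgg}. Then $g\leq y+D\leq x+3U+D$. If $y_e=0$, then $g_e=0$. Otherwise
$y_e\geq U$, so $g_e\leq y_e+D\leq(1+\frac2\mu)y_e$. Now take expectations.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:viol}}
Apply Lemma~\ref{lem:class} to $K_0$ with $(\mu,D)=(\ld,\dmax)$, and to $K_i$ with
$(\mu,D)=(\frac12,D_i)$ for $i\geq1$. The sum $f$ of the resulting flows satisfies
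\[
f-x\ \leq\ \Bigl(1+\frac{3\ld}2\Bigr)\dmax+\frac74\sum_{i\geq1}D_i
\ =\ (1+5\ld)\,\dmax\ =\ (1+\e)\,\dmax .
\]
Moreover, $\E[f]\leq\max\{1+\frac2\ld,\,5\}\,x=(1+\frac{10}\e)\,x$. For a deterministic
algorithm, take the cheapest outcome in each of the at most $|K|$ nonempty classes.
\end{proofof}

\section{An LP-rounding algorithm with near-optimal cost}\label{sec:cost}

\subsection{An overview}
Lemma~\ref{lem:class} loses a constant factor in cost, so we want to apply it only to an
$\e$ fraction of the flow. To this end we route terminals part of the way. A
{\em partial routing} consists of a path $W_t$ ending at $v_t$ for each terminal $t$, where
$W_t$ may have no arcs. Its load is $z=\sum_td_t\chi^{W_t}$. In the {\em residual instance},
each $t$ keeps its demand and is moved to the first node of $W_t$. A vector $r\geq0$ is a
flow for the residual instance exactly when $z+r$ has the balances of $x$. If $g$ is an
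unsplittable flow for the residual instance, then $z+g$ is one for the original instance,
since $G$ is acyclic.

Suppose that the demands lie in $[1,\frac32]$. Flow integrality gives each terminal a path
that carries one unit. The difficulty is that the extra demand $d_t-1$ must follow the same
path. We deal with this differently on the two parts of the path.

Near the terminal, the path visits only nodes that few other paths visit. There we can
afford a separate rounding error for each terminal. We round the amount $d_t-1$ that
strays from this part of the path to $0$ or $1$. With probability at least $\frac12$ nothing
strays, and the terminal can be moved up to a node with large inflow.

From such nodes back to the source, we repack part of the flow into paths of width $2$,
each of which is wide enough for any one terminal. This needs a subflow that delivers an
even integer to every node. Large inflow provides the slack to construct it greedily.

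\subsection{Algorithm details and analysis}
Let $\gamma=\frac{11}{12}$. The following lemma describes one step of the algorithm.

\begin{lemma}\label{lem:partial}
Suppose that all demands lie in $[1,\frac32]$, and let $x$ be a flow for $K$. There is an
explicit random partial routing, with load $z$, together with a flow $r$ for its residual
instance, such that:
\begin{enumerate}[(i),nosep]
\item $\E[z+r]=x$, and $\|z+r-x\|_\infty\leq12$ always;
\item $\E[r]\leq\gamma x$, and $r\leq\gamma x+15$ always.
\end{enumerate}
\end{lemma}

For $i\geq1$, let $\theta_i=(\frac23)^i\dmax$ and
$K_i=\{t:\theta_i<d_t\leq\frac32\theta_i\}$. The algorithm for Theorem~\ref{thm:cost}
processes each nonempty class $K_i$ as follows, and adds up the results.
\begin{enumerate}[nosep]
\item Rescale so that $\theta_i=1$, and let $r^{(0)}$ be the share of $K_i$.
\item For $j=1,\ldots,R$, apply Lemma~\ref{lem:partial} to $r^{(j-1)}$ and the current
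instance, obtaining $z^{(j)}$ and $r^{(j)}$. Pass to the residual instance.
\item Round $r^{(R)}$ to an unsplittable flow $g$ by Lemma~\ref{lem:class}, with $D=\frac32$
and $\mu=\frac23$. Return $z^{(1)}+\dots+z^{(R)}+g$.
\end{enumerate}

\paragraph{Analysis.}
We begin with the greedy construction mentioned in the overview. We then prove
Lemma~\ref{lem:partial} and deduce Theorem~\ref{thm:cost}.

\begin{lemma}\label{lem:even}
Let $N\geq0$ be an integral vector with balance $n_v\geq0$ at each node $v\neq s$. Suppose
that $N(\din(v))\geq4$ whenever $n_v>0$. We can compute integers $m_v$ with
$0\leq m_v\leq n_v$, and a vector $h$ with $N/2\leq h\leq N$ whose balance at each $v\neq s$
is $2m_v$.
\end{lemma}

\begin{proof}
Process the nodes $v\neq s$ in reverse topological order. When we reach $v$, the vector $h$
is already defined on $\dout(v)$ and lies between $N/2$ and $N$ there. Put
\[
I=N(\din(v))=N(\dout(v))+n_v,\qquad O=h(\dout(v)),
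\]
and note that $O\leq I$. Let $m_v$ be the largest integer in $\{0,\ldots,n_v\}$ with
$O+2m_v\leq I$.

We claim that $O+2m_v\geq I/2$. If $m_v=n_v$, then
$O+2m_v\geq N(\dout(v))/2+2n_v\geq I/2$. Otherwise $n_v>0$, so $I\geq4$, and the maximality
of $m_v$ gives $O+2m_v>I-2\geq I/2$.

Now set $h_e=\frac{O+2m_v}{I}\,N_e$ for $e\in\din(v)$, or $h_e=0$ if $I=0$. The balance of
$h$ at $v$ is $2m_v$, and $N_e/2\leq h_e\leq N_e$ on $\din(v)$.
\end{proof}

\begin{proofof}{Lemma~\ref{lem:partial}}
Let $\rho_t=d_t-1\in[0,\frac12]$. Using \eqref{eq:dec}, write $x=u+w$, where $u=\sum_tx^t$
and $w=\sum_t\rho_tx^t$. Note that $u\geq\frac23x$. We apply Lemma~\ref{lem:tu} three times.

\medskip\noindent{\em Stage 1: a path for each terminal.}
Let $F$ be a $1$-rounding of $u$, and decompose it as $F=\sum_t\chi^{P_t}$, where $P_t$ is
an $s$--$v_t$ path. Call a node $v$ {\em big} if $v=s$ or $F(\din(v))\geq8$. The
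{\em anchor} $a_t$ of $t$ is the last big node on $P_t$. It splits $P_t$ into a {\em trunk}
$T_t$ from $s$ to $a_t$ and a {\em tail} $Q_t$ from $a_t$ to $v_t$. Let
$T=\sum_t\chi^{T_t}$. We record two facts.
\begin{enumerate}[(a),nosep]
\item Each arc lies on at most $7$ tails, because the head of a tail arc is not big. Hence
$T\geq F-7$.
\item If $v\neq s$ is big, then $T(\din(v))=F(\din(v))\geq8$, because every path that enters
$v$ does so on its trunk.
\end{enumerate}

\medskip\noindent{\em Stage 2: settling the tails.}
Let $b=\sum_t\rho_t\chi^{T_t}$, so that $b\leq T/2$. Form an auxiliary digraph from two
copies of $G$ that share only the node $s$. Reverse the arcs of the second copy. For each
$t$, add an arc from $v_t$ in the first copy to $a_t$ in the second. Put $w$ on the first
copy, $b$ on the second, and $\rho_t$ on the arc of $t$. This is a circulation. Finally,
split each node $v\neq s$ of the second copy into an entry node and an exit node, joined by
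an arc. This arc carries all the flow through that node, which is $b(\din(v))$. Here and
below, $\din$ refers to the original orientation.

Take a $1$-rounding of this circulation. Let $X$, $B$ and $\xi_t\in\{0,1\}$ be the rounded
values of $w$, $b$ and $\rho_t$. We view $X,B\geq0$ as vectors on $E$. At a node $v\neq s$,
the balance of $X$ is $\sum_{t:v_t=v}\xi_t$, and the balance of $B$ is
$\sum_{t:a_t=v}\xi_t$. Therefore $X-B-\sum_t\xi_t\chi^{Q_t}$ is a circulation in $G$, and
\begin{equation}\label{eq:y}
y:=\sum_td_t\chi^{P_t}+X-B-\sum_t\xi_t\chi^{Q_t}
\end{equation}
has the balances of $x$. Since $\sum_td_t\chi^{P_t}=F+b+\sum_t\rho_t\chi^{Q_t}$, we have
\begin{equation}\label{eq:err}
y-x=(F-u)+(X-w)-(B-b)-\sum_t(\xi_t-\rho_t)\chi^{Q_t}.
\end{equation}
The first term has mean zero, and the other three have mean zero given Stage 1. By (a),
$\|y-x\|_\infty\leq1+1+1+7=10$.

Call $t$ {\em settled} if $\xi_t=0$, and let $N=T-B$. The balance $n_v$ of $N$ at $v\neq s$
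is the number of settled terminals with anchor $v$. Since $b\leq T/2$, the rounding ensures
\begin{equation}\label{eq:N}
N_e\geq\lfloor T_e/2\rfloor\geq0\quad\forall e\in E,\qquad
N(\din(v))\geq\bigl\lfloor T(\din(v))/2\bigr\rfloor\quad\forall v\neq s,
\end{equation}
where the second bound comes from the split nodes. Anchors are big, so (b) gives
$N(\din(v))\geq4$ whenever $n_v>0$. We can also rewrite \eqref{eq:y} as
\begin{equation}\label{eq:split}
y=\sum_{t\text{ settled}}d_t\chi^{Q_t}+N+y',\qquad\text{where}\quad
y':=b+X+\sum_{t\text{ not settled}}\rho_t\chi^{Q_t}\ \geq\ 0 .
\end{equation}

\medskip\noindent{\em Stage 3: widening the trunks.}
Apply Lemma~\ref{lem:even} to $N$, obtaining $h$ and $\{m_v\}$. The vector $h/2$ has
integral balances. Let $H$ be a $1$-rounding of it. Then $H$ decomposes into paths from $s$,
of which $m_v\leq n_v$ end at $v$. Assign the paths ending at $v$ to distinct settled
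terminals with anchor $v$. Let $J$ be the set of terminals that receive a path, and let
$S_t$ be the path of $t\in J$. Thus $H=\sum_{t\in J}\chi^{S_t}$.

We now define the partial routing. If $t\in J$, then $W_t$ is $S_t$ followed by $Q_t$. If
$t\notin J$ is settled, then $W_t=Q_t$. Otherwise $W_t$ has no arcs. The load is
\[
z=\sum_{t\text{ settled}}d_t\chi^{Q_t}+\sum_{t\in J}d_t\chi^{S_t}.
\]
Set $r=y+(2H-h)-z$. Since $2H-h$ is a circulation, $z+r$ has the balances of $x$. By
\eqref{eq:split},
\[
r=y'+(N-h)+\sum_{t\in J}(2-d_t)\chi^{S_t}\ \geq\ 0 .
\]
So $r$ is a flow for the residual instance.

\medskip\noindent{\em The guarantees.}
Given the first two stages, $2H-h$ has mean zero, and its entries are at most $2$ in
absolute value. Together with \eqref{eq:err}, this proves (i).

For (ii), we bound $z$ from below. Since $d_t\geq1$, we have
$z\geq\sum_t(1-\xi_t)\chi^{Q_t}+H$. Condition on Stage 1. Then $\E[\xi_t]\leq\frac12$, and
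\[
\E[H]=\E[h]/2\geq\E[N]/4=(T-b)/4\geq T/8 .
\]
So the conditional expectation of $z$ is at least $(F-T)/2+T/8\geq F/8$. Removing the
conditioning gives $\E[z]\geq u/8\geq x/12$, and then $\E[r]\leq\gamma x$ by (i).

Finally, \eqref{eq:N}, (a), and $F\geq u-1$ show that every outcome satisfies
\[
z\ \geq\ H\ \geq\ \frac N4-1\ \geq\ \frac{T-1}8-1\ \geq\ \frac{u-9}8-1\ \geq\ \frac x{12}-3 .
\]
Hence $r\leq x+12-z\leq\gamma x+15$.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:cost}}
Fix a class and rescale it as in step 1. Write $\bar x=r^{(0)}$ and
$\bar z=\sum_{j=1}^Rz^{(j)}$. Applying Lemma~\ref{lem:partial} $R$ times gives
\[
\E[\bar z+r^{(R)}]=\bar x,\quad\ \|\bar z+r^{(R)}-\bar x\|_\infty\leq12R,\quad\
\E[r^{(R)}]\leq\gamma^R\bar x,\quad\ r^{(R)}\leq\gamma^R\bar x+180 .
\]
Our choice of $R$ ensures that $\gamma^R\leq\exp(-R/12)\leq\e/3$. By Lemma~\ref{lem:class},
we have $g\leq r^{(R)}+3$ and $\E[g\mid r^{(R)}]\leq4r^{(R)}$. So the unsplittable flow
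$\bar f=\bar z+g$ for this class always satisfies
\[
(1-\e)\,\bar x-(12R+180)\ \leq\ \bar z\ \leq\ \bar f\ \leq\ \bar x+12R+3,
\]
and $\E[\bar f]\leq\bar x+3\,\E[r^{(R)}]\leq(1+\e)\,\bar x$. Now undo the scaling and sum over
the classes. As $\sum_{i\geq1}\theta_i=2\dmax$, we obtain the stated load bounds, as well as
$\E[f]\leq(1+\e)x$.

To make the algorithm deterministic, let $\omega_j=1+3\gamma^{R-j}$ for $0\leq j\leq R$.
Given $r^{(j-1)}$, Lemma~\ref{lem:partial} yields
\[
\E\bigl[c(z^{(j)})+\omega_j\,c(r^{(j)})\bigr]
\ \leq\ \bigl(1+(\omega_j-1)\gamma\bigr)\,c(r^{(j-1)})\ =\ \omega_{j-1}\,c(r^{(j-1)}).
\]
The outcomes of iteration $j$ can be listed, so we choose one that minimizes
$c(z^{(j)})+\omega_j\,c(r^{(j)})$. In step 3 we choose the cheapest outcome, which has
$c(g)\leq4\,c(r^{(R)})=\omega_R\,c(r^{(R)})$. These inequalities telescope to
$c(\bar f)\leq\omega_0\,c(\bar x)\leq(1+\e)\,c(\bar x)$. The load bounds still hold, because
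they hold for every outcome. The running time is verified in Appendix~\ref{app:time}.
\end{proofof}

\section{Towards a \boldmath$\bigl(1,O(1)\bigr)$-rounding}\label{sec:towards}
Two limiting cases remain open. One is whether an $\bigl(O(1),1\bigr)$-rounding always
exists. The other is whether a $\bigl(1,O(1)\bigr)$-rounding always exists. Since an instance
has finitely many routings, the second question is equivalent to asking whether the factor
$O(\log\frac1\e)$ in the upper bound of Theorem~\ref{thm:cost} can be replaced by an absolute
constant. Our analysis pays an additive constant in each iteration, and we do not know how
to avoid this.

One might also hope for an analogue of our results in the abstract setting of~\cite{LS16}.
There one minimizes $c^\intercal x$ over the vertices of a polytope $\mathcal P$ subject to
$Ax\leq b$, given a face-preserving rounding algorithm. With only a one-sided guarantee,
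no such analogue holds. Let $\mathcal P$ be the segment between $(1,0)$ and $(0,1)$, and take
$c=(0,1)$, $A=(L,0)$ and $b=L-\Delta$, where $0<\Delta<L$. Rounding every point other than
$(1,0)$ to $(0,1)$ is face-preserving and never increases $Ax$. The LP optimum is $\Delta/L$,
yet the only vertex with violation less than $\Delta$ has cost $1$. Both $\Delta$ and
$L/\Delta$ can be arbitrarily large. So an additive reduction must use some structure of the
polytope. For flows, Lemmas~\ref{lem:gran} and~\ref{lem:partial} supply it.

\appendix
\section{Running time in Theorem~\ref{thm:cost}}\label{app:time}
There are at most $|K|$ nonempty classes, and each undergoes $R=O(1+\log\frac1\e)$
iterations. An iteration applies Lemma~\ref{lem:tu} three times in succession, to digraphs
with $O(|V|+|E|+|K|)$ arcs. So it has polynomially many outcomes, which can be listed in
time polynomial in the encoding length of its input flow.

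It remains to show that encoding lengths do not grow from one iteration to the next. In the
proof of Lemma~\ref{lem:partial}, the output is $r=y+2H-h-z$. By \eqref{eq:y}, each entry of
$y+2H-z$ is an integer combination of $1$ and the rescaled demands. By induction along the
order used in Lemma~\ref{lem:even}, the entries of $h$ have a common denominator that
divides the product of the nonzero numbers $N(\din(v))$, each of which is at most $|K|$.
Finally, $r$ is an acyclic flow, so its entries are at most $\frac32|K|$. Hence the encoding
length of $r$ is bounded by a polynomial in the size of the graph and the demands,
regardless of the flow from which the iteration started. \qed

\end{document}
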